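# The nonabelian (2,0) theory in the non-minimal twist: existence, rigidity and the ADE classification

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct the observables of the holomorphic-topological twist of the interacting six-dimensional (2,0) theory, as a factorization algebra on $\mathbb C$ with values in framed $E_4$-algebras. We prove that a theory with Coulomb branch $\mathfrak h/W$ and nonzero $p_1$-anomaly exists if and only if the reflection group $W$ is of type ADE. Its Ω-deformation is then necessarily the principal W-algebra. The main step is a rigidity theorem for vertex algebra quantizations of the arc space of $\mathfrak h/W$.

## 1. Introduction

Saberi and Williams [SW] computed the non-minimal twist of the abelian (2,0) theory. It lives on $M^4\times\mathbb C$, and is topological along $M$ and holomorphic along $\mathbb C$. They asked for interacting versions and for a connection with the AGT correspondence [AGT].

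Physics predicts that interacting theories exist, that they are classified by ADE diagrams, and that their equivariant operators form W-algebras. We prove these three statements for algebras of observables. The input is the algebra of local operators, which we now describe.

### 1.1 Setting

Let $W$ be an irreducible finite real reflection group. It acts on a complexified Euclidean space $\mathfrak h$ with orthonormal coordinates $x_1,\dots,x_r$. The local operators of $r$ abelian theories form the Poisson vertex algebra
$$\mathbb C[x_a^{(n)}:n\ge0],\qquad \{x_a{}_\lambda x_b\}=\delta_{ab}\lambda .$$
Here $x^{(n)}=\partial^nx$, and the bracket is the secondary product given by descent [BBBDN, OY].

In the interacting theory, the local operators should be freely generated by the half-BPS operators [BRvR]. These are the basic invariants $w_1=T=\frac12\sum x_a^2,\ w_2,\dots,w_r$, of degrees $d_i$. So we put
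$$P=P_W=\mathbb C[w_i^{(n)}]\subset\mathbb C[x_a^{(n)}].$$
This is closed under the bracket, by Solomon's theorem that invariant differential forms are forms on $\mathfrak h/W$. We give $w_i^{(n)}$ *weight* $d_i+n$ and *charge* $d_i$. Cohomological degree is twice the charge.

Write $H^\bullet(BSO(4))=\mathbb C[e,p_1]$, where $e$ is the Euler class. A *quantization* of $P$ over this ring is a free bigraded family $V$ of vertex algebras with the following properties: it is commutative modulo $e$, and its fibre at the origin, with the bracket $e^{-1}[\,\cdot\,{}_\lambda\,\cdot\,]$, is $P$. General base rings are treated in §2. The *anomaly* $a\in\mathbb Ce\oplus\mathbb Cp_1$ is defined by
$$\{T_\lambda T\}=(\partial+2\lambda)T+a\lambda^3 .$$
The central charge is $12a/e$.

**Definition.** A *twisted theory* is a factorization algebra $\mathcal A$ on the affine line with values in framed $E_4$-algebras. Its *Ω-deformation* is the cohomology of the homotopy fixed points $\mathcal A^{hSO(4)}$. The theory has *type $W$* if its Ω-deformation is the factorization algebra of a quantization of $P_W$.

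The framed $E_4$-structure is what defines the observables on every oriented four-manifold, by factorization homology.

### 1.2 Results

**Main Theorem.** *A twisted theory of type $W$ with anomaly $a\notin\mathbb Ce$ exists if and only if $W$ is the Weyl group of a simply laced Lie algebra $\mathfrak g$. In that case every $a$ occurs, and the Ω-deformation of any theory of type $W$ is the principal W-algebra of $\mathfrak g$ with central charge $12a/e$.*

Put $e=\varepsilon_1\varepsilon_2$ and $p_1=\varepsilon_1^2+\varepsilon_2^2$. The M5-brane anomaly
$$12a=re+h^\vee\dim\mathfrak g\,(p_1+2e)$$
then gives the AGT algebra $\mathcal W^k(\mathfrak g)$ with $k+h^\vee=-\varepsilon_2/\varepsilon_1$.

The Main Theorem is the combination of the following three results.

**Theorem A (rigidity).** *For $\mathfrak g$ simply laced, the principal W-algebras form a quantization $\mathcal W_{\mathfrak g}$ of $P_W$ over $\mathbb C[e,a]$. Every quantization of $P_W$, over any base, is isomorphic to the base change of $\mathcal W_{\mathfrak g}$ along its own $(e,a)$.*

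In particular, by the Rees construction, a graded vertex algebra with a charge filtration whose associated graded is $P_W$ is a W-algebra $\mathcal W^k(\mathfrak g)$.

**Theorem B (ADE).** *If $P_W$ has a quantization over $\mathbb C[e,p_1]$ with $a\notin\mathbb Ce$, then $W$ is of type ADE.*

**Theorem C (construction).** *Let $V$ be a vertex algebra over $\mathbb C[e,p_1]$ which is free, non-negatively graded by charge, and commutative modulo $e$. Then $V$ is the Ω-deformation of a twisted theory whose local operators are $V/(e,p_1)$.*

### 1.3 Previous results

*Existence.* The abelian theory is the subject of [SW]. Butson [Bu, §1.5] proposed that $\mathcal W(\mathfrak{gl}_r)$ has a framed $E_4$-enhancement. Assuming this, he defined vertex algebras for four-manifolds. Theorem C, applied to $\mathcal W_{\mathfrak{sl}_r}$ tensored with a Heisenberg algebra, provides this enhancement on the affine line.

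*Rigidity.* Beem, Rastelli and van Rees [BRvR] conjectured that the chiral algebra of the (2,0) theory is $\mathcal W_{\mathfrak g}$. They noted that their argument lacked a uniqueness theorem. Such theorems were known in small rank by direct calculation, and in type A under a generation hypothesis [Li]. I know of none that covers all ADE types. Butson and Nair [BN] develop a general deformation theory of chiral quantizations.

*Classification.* Physical derivations of the ADE classification use anomalies of strings or Wess–Zumino terms [He, CDY]. Theorem B uses only local operators. It assumes no Lie algebra, lattice or unitarity. It makes precise the folklore that the symmetry $\varepsilon_1\leftrightarrow\varepsilon_2$ should force Feigin–Frenkel self-duality.

*Scope.* The algebra $P_W$ is our definition of the local operators; we do not derive it from the untwisted theory. We prove uniqueness of the Ω-deformation, not of the chain-level object $\mathcal A$. Extended defects are not treated.

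## 2. Quantizations and W-algebras

A *base* is a graded commutative ring $R=\bigoplus_{n\ge0}R_n$ with $R_0=\mathbb C$, together with an element $e\in R_2$. An *$e$-vertex algebra* is a Lie conformal algebra over $R$ with a unital product, for which $\partial$ is a derivation, such that
$$ab-ba=e\int_{-\partial}^0\{a_\lambda b\}d\lambda,$$
$$(ab)c-a(bc)=e\Big(\int_0^\partial d\lambda\,a\Big)\{b_\lambda c\}+e\Big(\int_0^\partial d\lambda\,b\Big)\{a_\lambda c\},$$
$$\{a_\lambda bc\}=\{a_\lambda b\}c+b\{a_\lambda c\}+e\int_0^\lambda\{\{a_\lambda b\}_\mu c\}d\mu .$$
For $e=0$ this is a Poisson vertex algebra. When $e$ acts injectively, it is a vertex algebra with $[a_\lambda b]=e\{a_\lambda b\}$ [BK].

A *quantization* of $P$ is an $e$-vertex algebra $V$, graded by weight and charge and free over $R$, with an isomorphism $V/R_+V\cong P$. Here $R_n$ has weight $0$ and charge $n$. The bracket lowers charge by $2$ and weight by $1$, where $\lambda$ has weight $1$. A quantization with $e=0$ is a *Poisson deformation*.

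*Generators* of $V$ are homogeneous lifts of the $w_i$. The ordered monomials in their derivatives form an $R$-basis. The lift of $T$ is unique, so the anomaly $a\in R_2$ is well defined.

For a mirror $H$ of $W$, let $x_H$ be a unit linear form vanishing on $H$. Let $B=\mathfrak h/W$, and let $\Delta=\det(\nabla w_i\cdot\nabla w_j)$. It is a nonzero multiple of $\prod_Hx_H^2$.

Now let $W$ be the Weyl group of a simple Lie algebra $\mathfrak g$. Let $\alpha_i$ be the simple roots, with long roots of squared length $2$, and put $x_{H_i}=\alpha_i/|\alpha_i|$. Over $\mathbb C[\varepsilon_1,\varepsilon_2]$, with $\deg\varepsilon_j=1$ and $e=\varepsilon_1\varepsilon_2$, let $\mathcal H$ be the Heisenberg $e$-vertex algebra $\{x_a{}_\lambda x_b\}=\delta_{ab}\lambda$. Put
$$s_i=\sqrt{-1}\Big(\frac{|\alpha_i|\varepsilon_1}{2}+\frac{\varepsilon_2}{|\alpha_i|}\Big),\qquad T_i=\tfrac12x_{H_i}^2+s_ix_{H_i}' .$$
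Let $\mathcal H_i\subset\mathcal H$ be generated by $T_i$ and the currents orthogonal to $\alpha_i$.

We use the theorem of Feigin and Frenkel [FBZ, Ch. 15]: for generic $\varepsilon_1,\varepsilon_2$, the intersection of the $\mathcal H_i$ is $\mathcal W^k(\mathfrak g)$ with $k+h^\vee=-\varepsilon_2/\varepsilon_1$, and it has the same character as $P$. The following integral form is close to that of [BFN].

**Proposition 2.1.** *The algebra $\mathcal W=\bigcap_i\mathcal H_i$ is a quantization of $P$, and its fibres with $e\ne0$ are the algebras $\mathcal W^k(\mathfrak g)$. For $\mathfrak g$ simply laced it descends to a quantization $\mathcal W_{\mathfrak g}$ over $\mathbb C[e,a]=\mathbb C[e,p_1]$.*

*Proof.* At $\varepsilon=0$, the PBW basis of $\mathcal H_i$ becomes a basis of the ring $P_i$ of differential polynomials on the quotient of $\mathfrak h$ by the $i$-th simple reflection. So $\mathcal H_i$ is a direct summand of $\mathcal H$.

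An element of $\bigcap P_i$ is $W$-invariant, so it lies in $P[\Delta^{-1}]$. It has no pole along any component of $\Delta=0$, since every mirror is conjugate to some $H_i$. Hence $\bigcap P_i=P$.

In each weight, the homogeneous map of free modules $\mathcal H\to\bigoplus\mathcal H/\mathcal H_i$ therefore has the same rank at the origin as generically. So its kernel is free and commutes with base change. The Miura map of $\mathcal W^k(\mathfrak g)$ is injective for all $k$ [Ar, §5], so the description of the fibres follows from the generic case by continuity.

The lift of $T$ is $\frac12\sum x_a^2+Q\cdot x'$, where $x_{H_i}(Q)=s_i$. Thus
$$a=re/12-Q\cdot Q.\tag{2.1}$$

For $\mathfrak g$ simply laced, all $s_i$ equal a single $s$, and the construction works over $\mathbb C[e,s]$. Let $w_0$ be the longest element of $W$. The involution $x\mapsto w_0x$, $s\mapsto-s$ permutes the $\mathcal H_i$ and is trivial on $P$. Averaging generators over it descends $\mathcal W$ to $\mathbb C[e,s^2]$. Finally $Q=\sqrt2s\rho$ and $12|\rho|^2=h^\vee\dim\mathfrak g$, so (2.1) is the M5-brane anomaly. In particular $\mathbb C[e,s^2]=\mathbb C[e,a]$. ∎

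## 3. The Poisson cohomology of $P$

Away from $\Delta=0$ the bracket of $P$ is constant in the coordinates $x_a$, and its deformations are locally trivial [Ge]. We show that they are detected at the generic points of the discriminant. The strategy is modelled on Namikawa's for symplectic singularities [Na].

Let $A=P\otimes\Lambda[\theta_i^{(n)}]$ and $F=A/\partial A$. Write $A^p_k$ for the part of degree $p$ in $\theta$ with $k$ derivatives. Give $\theta_i$ weight $1-d_i$.

We use the standard formalism [Ge]. The space $F$ carries the Schouten bracket, $F^1$ consists of evolutionary vector fields, and $F^2$ consists of skew $\lambda$-brackets. The Jacobi identity is $[\pi,\pi]=0$. The bracket of $P$ is
$$\pi_0=\tfrac12\int\sum\eta_a\eta_a',\qquad \eta_a=\sum_i\frac{\partial w_i}{\partial x_a}\theta_i .$$
The differential $[\pi_0,\cdot\,]$ is induced by a derivation $d:A^p_k\to A^{p+1}_{k+1}$. It commutes with $\partial$, and where $\Delta\ne0$ it is given by
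$$dx_a=\eta_a',\qquad d\eta_a=0 .$$

Each $A^p_k$ is a finite free $\mathcal O(B)$-module, and $d$ extends to étale neighbourhoods and completions. Checking on $x_a^{(n)}$ and $\eta_a^{(n)}$ gives
$$[d,\partial/\partial\theta_1]=\partial,\qquad[d,\partial/\partial\theta_1']=\text{weight}.\tag{3.1}$$

For the dihedral group $I_2(m)$, $m\ge2$, take null coordinates $u,v$ and put $T=uv$, $U_0=u^m+v^m$. Then
$$\{T_\lambda U_0\}=(\partial+m\lambda)U_0,\qquad\{U_0{}_\lambda U_0\}=m^2(\partial+2\lambda)T^{m-1}.\tag{3.2}$$

For $b\in\mathfrak h$, let $\hat A_b$ be the completion of $A$ at the image of $b$ in $B$, and let $\hat F_b=\hat A_b/\partial\hat A_b$.

**Lemma 3.1.** *Suppose the stabilizer $W'$ of $b$ is irreducible, with fixed space $\mathfrak h''$. Then*
$$H(\hat A_b)=H(A_{W'})\otimes\Lambda[\eta_a:a\text{ along }\mathfrak h''],$$
*and $H(A_{W'})$ has weight zero. In rank one, $H(A_{W'})$ has basis $1$ and $\gamma=\theta\theta'\theta''$.*

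*Proof.* Centre the coordinates of $\mathfrak h''$ at $b$. For fixed $(p,k)$, the space $\hat A_b$ is the product of the weight spaces of $A_{W'}\otimes A''$, where $A''$ is the complex of $\mathfrak h''$. In $A''$ we have $dx^{(n)}=\eta^{(n+1)}$, so $H(A'')=\Lambda[\eta]$. The claim about weights follows from (3.1).

In rank one, $d\theta=\theta\theta'$. The weight-zero subcomplex has basis $1,\ \theta',\ \theta\theta'',\ \gamma$, and $d\theta'=\theta\theta''$. ∎

For each conjugacy class of mirrors $H$, fix a point $b_H\in H$ lying on no other mirror.

**Theorem 3.2.** *Let $k>0$. Then $H^p(A)_k=0$ for $p\le2$, and the map $H^3(A)_k\to\bigoplus_HH^3(\hat A_{b_H})_k$ is injective. In particular $H^3(A)_k=0$ unless $k=3$.*

*Proof.* Let $\mathfrak h_1$ be the set of points lying on at most one mirror, and let $B_1=\mathfrak h_1/W$. Hypercohomology is graded by $k-p$, which $d$ preserves.

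*Step 1: codimension one.* Let $E=(\Omega^\bullet_{\mathfrak h}\otimes\Lambda[\eta_a])^W$, a complex of sheaves on $B$. The rule $dx_a\mapsto\eta_a'$ defines a map $E\to A$ over $\Delta\ne0$. This map is a quasi-isomorphism on affine open sets there, because the remaining variables pair off under $d$.

The map extends over $B_1$. Indeed, in rank one $E$ is generated over $\mathbb C[T]$ by
$$1,\qquad x\eta=2T\theta,\qquad x\eta'=dT,\qquad \eta\eta'=2T\theta\theta' .$$

Let $C$ be the cone of $E\to A$, and let $C_1$ be the rank-one cone. Then $H(C_1)=\mathbb C\gamma$, and $C_1[T^{-1}]$ is acyclic.

The cohomology $\mathbb H(B_1,C)$ equals the cohomology with support in the discriminant. Put $H^\circ=H\cap\mathfrak h_1$. The formal neighbourhood of the corresponding component of the discriminant is a free finite quotient of that of $0\times H^\circ$ in $\mathbb A^1_T\times H^\circ$. So this component contributes the invariants in
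$$\mathbb C\gamma\otimes H_{dR}(H^\circ)\otimes\Lambda[\eta_a:a\text{ along }H].$$
Thus $\mathbb H^p(B_1,C)=0$ for $p\le2$, and $\mathbb H^3(B_1,C)=\bigoplus_H\mathbb C\gamma$. The latter is detected by completing at the points $b_H$.

Let $\omega\in H^p(A)_k$, with $p\le3$ and $k>0$, and suppose it vanishes in every $\hat A_{b_H}$. For $p\le 2$ this is automatic. Then $\omega|_{B_1}$ comes from a class $\zeta$ in
$$\mathbb H^p(B_1,E)_k=\big(H^k_{dR}(\mathfrak h_1)\otimes\Lambda^{p-k}[\eta]\big)^W .$$
The complement of $\mathfrak h_1$ has codimension two, so this group vanishes unless $p=k=3$. In that case it is $H^3_{dR}(B_1)$, which the residue map identifies with $\bigoplus_Z\mathbb C$. Here $Z$ runs over the components of $B\setminus B_1$.

*Step 2: higher codimension.* Let $X=\operatorname{Spec}P$, and let $Y\subset X$ be the preimage of $B\setminus B_1$. All closed sets below are defined by finitely many polynomials, so local cohomology is computed by finite Čech complexes. We claim:

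(a) $\mathbb H^p_Y(X,A)=0$ for $p\le3$;

(b) the Thom classes of the components $Z$ are linearly independent in $\mathbb H^4_Y(X,A)$.

Choose equations $y_1,y_2\in\mathcal O(B)$ for $Z$ at its generic point. The elements $dy_1,dy_2\in A^1$ are linearly independent at the generic point of the preimage of $Z$. To see this, work étale locally and take $(y_1,y_2)=(T,U_0)$ for the dihedral stabilizer. By (3.2), their coefficient matrix at $T=U_0=0$ is
$$\begin{pmatrix}T'&(m-1)U_0'\\U_0'&m^2(T^{m-1})'\end{pmatrix},$$
which has nonzero determinant.

So there is a principal open set $X_Z$ which meets this component of $Y$ and no other, on which $y_1,y_2$ cut out $Y$ and $dy_1,dy_2$ extend to a basis of $A^1$. Let $\iota_1,\iota_2$ be the dual contractions, and put
$$L=[d,\ y_1\iota_1+y_2\iota_2].$$

Filter the complex $H^2_Y(X_Z,A^\bullet)$ by pole order. Consider a term with denominator $y_1^iy_2^j$, where $i,j\ge1$, and with $n\le2$ factors $dy$. On the associated graded, $L$ multiplies it by $n-i-j$. So $L$ is locally finite. Its generalized eigenspaces with nonzero eigenvalue are acyclic. The remaining one lies in $\theta$-degree at least $2$ and contains the Thom class $dy_1dy_2/y_1y_2$.

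Hence $\mathbb H^p_Y(X_Z,A)=0$ for $p\le3$, and the Thom class is nonzero. This proves (b).

The set $Y'=Y\setminus\bigcup X_Z$ has codimension at least $3$, so $H^j_{Y'}(X,A^p)=0$ for $j<3$. For (a) it remains to show that $d$ is injective on $H^3_{Y'}(X,P)$.

By (3.1), an element killed by $d$ is killed by $\partial$. Its annihilator $\mathfrak a\subset P$ is then $\partial$-stable. It also contains a power of $\Delta$, and is generated by polynomials in finitely many variables. If $f\in\mathfrak a$ has differential order $l$, then
$$\partial^jf=\sum_i\frac{\partial f}{\partial w_i^{(l)}}w_i^{(l+j)}+(\text{lower order}).$$
Taking $j$ large shows that $\partial f/\partial w_i^{(l)}\in\mathfrak a$. By induction on degree, $1\in\mathfrak a$. This proves (a).

*Step 3.* The image of $\zeta$ in $\mathbb H^p(B_1,A)$ extends to $X$, so its boundary in $\mathbb H^{p+1}_Y(X,A)$ vanishes. By (b), $\zeta=0$. Hence $\omega|_{B_1}=0$, and by (a), $\omega=0$. ∎

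The kernel of $\partial$ on $A$ consists of the constants. So for $k\ge2$ there is an exact sequence
$$H^2(A)_k\to H^2(F)_k\to H^3(A)_k\xrightarrow{\ \partial\ }H^3(A)_{k+1}.$$
The first group and the last map vanish. By Lemma 3.1 the same holds for $\hat A_b$.

**Corollary 3.3.** *For $k\ge2$ we have $H^2(F)_k\cong H^3(A)_k$. Likewise $H^2(\hat F_b)_k\cong H^3(A_{W'})_k$ when the stabilizer $W'$ of $b$ is irreducible.*

## 4. The versal quantization

### 4.1 Local central charges

Let $V$ be a Poisson deformation over $R$. Let $G(\lambda)$ be the matrix $\{w_i{}_\lambda w_j\}$ with all derivatives of the generators set to zero. By skew-symmetry, $\det(G/\lambda)$ is even in $\lambda$. Define
$$\det(G/\lambda)=\Delta+\Delta_2\lambda^2+\cdots,\qquad\kappa_H(V)=\big(x_H^2\Delta_2/\Delta\big)\big|_H .$$

A change of generators with linearization $J(\lambda)$ multiplies the determinant by $\det J(\lambda)\det J(-\lambda)$. This changes $\Delta_2/\Delta$ by a regular function. So $\kappa_H$ is invariant, even under changes of generators defined only formally near a point of $H$. For the Virasoro algebra, $\kappa=a$.

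A first-order deformation of degree $n$ is a cocycle of weight one in $F^2_{n+1}$, and changes of generators add coboundaries. By §3, such a cocycle is exact unless $n=2$.

For $n=2$, the cocycle is cohomologous near $b_H$ to a multiple of the Virasoro cocycle, and that multiple is $\kappa_H$. So $\kappa_H$ is constant along $H$. By Theorem 3.2, the cocycle is exact if all $\kappa_H$ vanish.

**Proposition 4.1.** *There is a quantization over a base $R^u$ from which every quantization is obtained, up to isomorphism, by base change. The ring $R^u$ is generated in degree two, by $e$ and one element $\kappa_H$ for each class of mirrors. Modulo $e$, these elements are the invariants defined above.*

*Proof.* A quantization with chosen generators is given by $e$ and the structure constants in the basis of ordered monomials. Those of degree zero are fixed by $P$, and the axioms are homogeneous polynomial equations in the others. So quantizations with generators are represented by a graded ring $\mathcal R$ with $\mathcal R_0=\mathbb C$.

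A tangent vector of degree $n$ is a quantization over $\mathbb C[t]/t^2$ with $\deg t=n$. Those with $e=0$ are exactly the first-order deformations above. For each $n$, choose elements of $\mathcal R_n$ that form a basis of linear functions on the coboundaries. Let $R^u$ be the quotient of $\mathcal R$ by all these elements.

Let $\varphi:\mathcal R\to R$ classify a quantization. Changing the generators by $\xi\in R_n\otimes F^1_n$ leaves $\varphi$ unchanged below degree $n$, and changes it by the coboundary $d\xi$ in degree $n$. So, degree by degree, we can make $\varphi$ factor through $R^u$.

The tangent space of $R^u$ is a complement to the coboundaries. It is therefore concentrated in degree two, where $e$ and the $\kappa_H$ separate its points. The graded Nakayama lemma finishes the proof. ∎

**Proof of Theorem A.** There is one class of mirrors, so $R^u$ has two generators of degree two. The map $R^u\to\mathbb C[e,a]$ that induces $\mathcal W_{\mathfrak g}$ is surjective, since it preserves $e$ and $a$. Hence it is an isomorphism. ∎

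### 4.2 Restriction to parabolic subgroups

**Lemma 4.2.** *Let $W'\subset W$ be an irreducible parabolic subgroup, and let $V$ be a Poisson deformation of $P_W$ over $R$. Then $P_{W'}$ has a Poisson deformation over $R$ with the same $\kappa_H$ for every mirror $H$ of $W'$.*

*Proof.* Choose $b$ with stabilizer $W'$. The bracket of $V$ is $\pi_0+\sum_{n\ge1}\pi_n$, where $\pi_n\in R_n\otimes(\hat F_b)^2_{n+1}$ and
$$d\pi_n=-\tfrac12\sum_{0<j<n}[\pi_j,\pi_{n-j}].$$

The weight-one part $F'$ of $F_{W'}$ is a dg Lie subalgebra of $\hat F_b$. Setting the variables of $\mathfrak h''$ to zero and taking weight one gives a chain retraction $\sigma:\hat F_b\to F'$. By Lemma 3.1 and Corollary 3.3, it is an isomorphism on $H^2$ for $k\ge2$.

Suppose that $\pi_1,\dots,\pi_{n-1}$ lie in $R\otimes F'$. Then so does $d\pi_n$. Hence $\pi_n-\sigma\pi_n$ is a cocycle killed by $\sigma$, and is therefore exact. A formal change of generators removes it. By induction we obtain a deformation of $P_{W'}$, and the $\kappa_H$ are unchanged. ∎

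## 5. Rank two

Let $W=I_2(m)$ with $m\ge4$, and let $K=\mathbb C$ or $\mathbb C[\delta]/\delta^2$. A *$K$-deformation* is obtained from a Poisson deformation over an evenly graded base $R$ by a homomorphism $R\to K$.

It is a Poisson vertex structure on $K[T^{(n)},U^{(n)}]$, graded by weight. Each term in the brackets of generators has an odd number of derivatives, counting $\lambda$. The terms with one derivative are those of $P$. It has invariants $a,\kappa_H\in K$.

Put $L_j=T_{(j+1)}$ for $j\ge-1$. These derivations satisfy $[L_j,L_l]=(j-l)L_{j+l}$. Let $\mathfrak m$ be the ideal generated by all $T^{(n)}$ and $U^{(n)}$.

We use two results of D'Andrea and Kac [DK].

* A Lie conformal algebra that is free of rank one has bracket a constant multiple of $\partial+2\lambda$.
* A finite semisimple Lie conformal algebra is a direct sum of algebras $\mathrm{Vir}$, $\mathrm{Cur}\,\mathfrak s$ and $\mathrm{Vir}\ltimes\mathrm{Cur}\,\mathfrak s$, with $\mathfrak s$ semisimple.

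**Lemma 5.1.** *Let $K=\mathbb C$, and let $m$ be odd or equal to $4$. If $a=0$, then all $\kappa_H=0$.*

*Proof.* We first arrange that $U$ is primary, meaning $\{T_\lambda U\}=(\partial+m\lambda)U$, and that the three-derivative part of $\{U_\lambda U\}$ involves only $T$. For odd $m$, both statements follow from the parity of the charge.

Let $m=4$. We have $L_3U=0$, $L_1U\in\mathbb CT'$ and $L_3T'=0$. Hence $L_4U=\frac12[L_3,L_1]U=0$. Next, $U_{(5)}U$ and $L_2U$ lie in $\mathbb CT$, so
$$0=L_2(U_{(5)}U)=4U_{(7)}U .$$
Thus no bracket has a constant term, and $\mathfrak m/\mathfrak m^2$ is a Lie conformal algebra of rank two containing $\mathrm{Vir}$.

By [DK] it has a homomorphism to $\mathrm{Vir}$ that is nonzero on $T$. This homomorphism must send $T$ to the standard generator $\ell$. Let the image of $U$ be $\sum f_j\partial^j\ell$. For $j\ne2$, homogeneity of $\{T_\lambda U\}$ gives
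$$f_j(\lambda+\partial)^j(\partial+2\lambda)=f_j(\partial+4\lambda)\partial^j,$$
so $f_j=0$. Replace $U$ by $U-f_2T''$, which spans the kernel.

The kernel is an ideal, and $\{T_\lambda U\}$ is linear by charge. So $U$ is now primary. The kernel has rank one and its bracket has degree three, so it is abelian. This gives the second condition.

In both cases, the three-derivative part of the bracket is a cocycle $\pi_2$ depending only on $T$ and $\theta=\theta_U$. The $\theta_T\theta\theta$-component of $d\pi_2=0$ says that $\pi_2$ is invariant under changes of the coordinate $z$, where $T$ has weight $2$ and $\theta$ has weight $1-m$. Where $T\ne0$, such a change makes $T$ constant. Therefore, for some constant $c$,
$$\pi_2=c\int T^{-1}\psi'\psi'',\qquad\psi=T^{(m-1)/2}\theta .$$

Put $g=\delta\pi_2/\delta T$. Varying around $T\equiv1$ gives
$$g|_{T\equiv1}=-c\big((m-1)\theta\theta'''+\theta'\theta''\big).$$
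By (3.2), the $\theta\theta\theta$-component of $d\pi_2=0$ is $\int(mU\theta'+(m-1)U'\theta)g=0$. Varying $U$ gives $\theta'g-(m-1)\theta g'=0$. At $T\equiv1$ this reads
$$c(m^2-1)\theta\theta'\theta'''=0 .$$
So $\pi_2=0$. ∎

**Lemma 5.2.** *If a $K$-deformation has $a=1$, then $m\in\{4,6\}$. Its pair of invariants $(\kappa_1,\kappa_2)\in K^2$ is one of at most two points of $\mathbb C^2$, which depend only on $m$.*

*Proof.* *Step 1: a primary generator.* The $L_j$ with $j\ge2$ integrate to the group of coordinate changes $z+O(z^3)$. Since $a=1$, the field $T$ is a projective connection, and this group acts simply transitively on $\operatorname{Spec}K[T^{(n)}]$. So its invariants map bijectively to the quotient by the differential ideal $(T)$.

Replace $U$ by its invariant lift. The elements $L_1U$, $(L_0-m)U$ and $(L_{-1}-\partial)U$ are invariant; for the last, note that $L_{-1}-\partial$ commutes with every $L_j$. All three lie in $(T)$, so they vanish. Thus $U$ is primary, and
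$$[L_j,U_{(n)}]=\big((m-1)(j+1)-n\big)U_{(n+j)}.\tag{5.1}$$

*Step 2: two constants determine the bracket.* The element $c_n=U_{(n)}U$ has weight $2m-1-n$, so it is at most linear in $U$. For $j\ge1$, formula (5.1) expresses $L_jc_n$ through $c_{n+j}$.

Suppose an element of positive weight, at most linear in $U$, is killed by all $L_j$ with $j\ge1$. Modulo $(T)$ it is a multiple of some $\partial^lU$. The ideal $(T)$ is $L_1$-stable, and $L_1\partial^lU=l(2m+l-1)\partial^{l-1}U$. So by Step 1 the element is a multiple of $U$.

Descending induction on $n$ now gives
$$\{U_\lambda U\}=Nb_0+Cb_1 .$$
Here $N=c_{2m-1}\in K$, and $C\in K$ is the coefficient of $U$ in $c_{m-1}$. The expressions $b_0,b_1$ have complex coefficients, depend only on $m$, and have degrees $0$ and $1$ in $U$.

Write $U=\nu U_0+\mu T^{m/2}+(\text{terms with derivatives})$, where $\nu$ is a unit and $\mu=0$ for odd $m$. The derivative-free coefficient of $\lambda$ in $\{U_\lambda U\}$ is
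$$m^2\Big(\mu T^{m/2-1}U+\big(2\nu^2-\tfrac12\mu^2\big)T^{m-1}\Big)\ne0 .\tag{5.2}$$

*Step 3: $N$ is a unit.* We may take $K=\mathbb C$. Suppose $N=0$. Then the Jacobi identity modulo $\mathfrak m^2$ says that the linear part of $Cb_1$ is a Lie conformal bracket of rank one. It has degree $m-1>1$, so it vanishes. Thus $C=0$, contradicting (5.2).

*Step 4: a finite-dimensional Lie algebra.* This construction is due to Bowcock and Watts [BW]. Consider the Lie algebra of modes $f_{(n)}$ with $n\ge0$. Let $\mathcal L_1$ be the subalgebra preserving $\mathfrak m$, and let $\mathcal L_2$ be the span of the modes of $K+\mathfrak m^2$.

Since $a$ and $N$ are units, $\mathcal L_1$ is spanned by $\mathcal L_2$, the $T_{(n)}$ with $n\le2$, and the $U_{(n)}$ with $n\le2m-2$. All these modes preserve $\mathfrak m^2$. The formula
$$[f_{(l)},g_{(n)}]=\sum_{j\le l}\binom lj(f_{(j)}g)_{(l+n-j)}$$
then shows that $\mathcal L_2$ is an ideal in $\mathcal L_1$.

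The quotient is $\mathfrak k=\mathfrak{sl}_2\oplus M$. By (5.1), $M$ is irreducible of dimension $2m-1$. The bracket on $M$ is $N\beta_0+C\beta_1$, where $\beta_0$ is $\mathfrak{sl}_2$-valued and $C\beta_1$ is $M$-valued. The maps $\beta_i$ come from the linear parts of the $b_i$.

By (5.1), $L_2c_{2m-3}=mN$. So $b_0$ has a nonzero linear part, which is a bidifferential operator of total order $2m-3$. Such an operator cannot vanish on all pairs of polynomials of degree at most $2m-2$. Hence $\beta_0\ne0$.

Take $K=\mathbb C$. Ideals of $\mathfrak k$ are $\mathfrak{sl}_2$-submodules, and neither summand is an ideal. So $\mathfrak k$ is simple. The centralizer of $L_0$ has dimension two, so $\mathfrak k$ has rank two. Since $\dim\mathfrak k=2m+2\ge10$, it is of type $B_2$ or $G_2$, and $m\in\{4,6\}$.

*Step 5: rigidity.* For either $K$, the $M$-component of the Jacobi identity on $M$ reads
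$$NJ_0+C^2J_1=0,$$
where $J_0$ and $J_1$ depend only on $m$.

If $J_0=0$, then $\beta_0$ alone defines a simple Lie algebra of type $B_2$ or $G_2$. It has an involution with fixed subalgebra $\mathfrak{sl}_2$. This is impossible: all automorphisms in these types are inner, so an involution fixes a Cartan subalgebra.

Hence $N$ is a fixed complex multiple of $C^2$. In particular $C$ is a unit, and we rescale $U$ so that $C=1$. The brackets of $T$ and $U$ now depend only on $m$. By (5.2), so do $\mu$ and $\nu^2$. The invariants $\kappa_H$ are determined by the brackets and by $(\mu,\nu)$, so only the sign of $\nu$ remains free. ∎

## 6. Proof of Theorem B

Let $V$ be a quantization over $\mathbb C[e,p_1]$ with $a\notin\mathbb Ce$. Then $V/e$ is a Poisson deformation with $a\ne0$. In particular, some $\kappa_H(V/e)$ is nonzero.

*Non-crystallographic groups.* Lemma 5.2 excludes $I_2(m)$ for $m=5$ and $m\ge7$. The groups $H_3$ and $H_4$ have one class of mirrors and a parabolic subgroup $I_2(5)$. Lemma 4.2 gives a deformation for $I_2(5)$ with $\kappa\ne0$. Its anomaly is nonzero by Lemma 5.1, contradicting Lemma 5.2.

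*Types $B_n$, $F_4$ and $G_2$.* There are two classes of mirrors, so $R^u=\mathbb C[e,\kappa_1,\kappa_2]/I$.

The quantization $V$ gives a map $R^u\to\mathbb C[e,p_1]$. It is surjective, because its image contains $e$ and $a$. So $I\subset(\ell)$ for a linear form $\ell\notin\mathbb Ce$.

The quantization $\mathcal W$ of Proposition 2.1 gives a map $R^u\to\mathbb C[\varepsilon_1,\varepsilon_2]$. Near $b_{H_i}$, the inclusion $\mathcal W/e\subset\mathcal H_i/e$ is a change of generators. Therefore
$$\kappa_{H_i}\longmapsto-s_i^2\equiv\frac{|\alpha_i|^2}{4}\varepsilon_1^2+\frac{\varepsilon_2^2}{|\alpha_i|^2}\pmod e .$$
There are two root lengths, so $e,\kappa_1,\kappa_2$ map to a basis of the quadratic forms in $\varepsilon_1,\varepsilon_2$. Let $\ell_j$ be the linear form mapping to $\varepsilon_j^2$. Then $I\subset(\ell_1\ell_2-e^2)$.

This quadric is irreducible, so $I\subset\big(\ell\,(\ell_1\ell_2-e^2)\big)$. Setting $e=0$, we obtain a Poisson deformation with invariants $\kappa_1,\kappa_2$ over
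$$R'=\mathbb C[\kappa_1,\kappa_2]/(\bar\ell\,\bar\ell_1\bar\ell_2).$$
In types $B_n$ and $F_4$, restrict it to a parabolic subgroup $B_2$ by Lemma 4.2.

The anomaly of the resulting rank-two deformation is nonzero at every point of $\operatorname{Proj}R'$. For $B_2$ this is Lemma 5.1. For $G_2$ it holds at $\bar\ell=0$ by hypothesis. At the other two points it follows from (2.1), because there $Q$ is a nonzero multiple of a real vector.

The scheme $\operatorname{Proj}R'$ has length three. If it is reduced, we get three $\mathbb C$-deformations with $a=1$ and distinct pairs $(\kappa_1,\kappa_2)$. If it is not, we get a $\mathbb C[\delta]/\delta^2$-deformation with $a=1$ and $(\kappa_1,\kappa_2)\notin\mathbb C^2$. Both contradict Lemma 5.2. ∎

## 7. Proof of Theorem C

Put $R=\mathbb C[e,p_1]$, with $e$ and $p_1$ in cohomological degree $4$. We first build a model of $V$ carrying a strict action of the homology of the framed little disks operad. We then apply formality.

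### 7.1 Factorization algebras

Consider pairs $(K,S)$, where $K$ is a commutative $\mathbb C$-algebra essentially of finite type and $S\subset K_{\rm red}$ is finite. Call two subsets *disjoint* if all differences between their elements are units.

These pairs are the colours of an operad $\mathfrak F$. An operation $((K_i,S_i))_i\to(K,S)$ is a family of maps $K_i\to K$ under which the $S_i$ become pairwise disjoint with union $S$.

A *factorization algebra on the affine line* is an $\mathfrak F$-algebra $\mathcal A$ with $\mathcal A_{K,\emptyset}\simeq K$, for which the maps
$$\mathcal A_{K,S}\otimes^L_KK'\to\mathcal A_{K',S},\qquad\mathcal A_{K,S}\otimes^L_K\mathcal A_{K,S'}\to\mathcal A_{K,S\sqcup S'}$$
are equivalences. This is the usual notion of a factorizing crystal on the Ran space [BD, §3.4]. It makes sense with values in complexes or in framed $E_4$-algebras.

Choose lifts of the points of $S$ to $K$, and put $\phi=\prod_{x\in S}(z-x)$. Let $O_S$ be the $\phi$-adic completion of $K[z]$, and let $L_S=O_S[\phi^{-1}]$. These rings do not depend on the lifts, and $L_{S\sqcup S'}=L_S\times L_{S'}$.

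We recall the standard factorization algebra of $V$ [BD, §§3.4, 3.6; Ro, §3]. It consists of $K$-flat $K\otimes R$-modules $V_{K,S}$ with vacuum vectors, and $V_{K,\{x\}}=K\otimes V$. Each $V_{K,S}$ is a chiral $V$-module at $S$. So it carries operators
$$\oint\!\cdots\!\oint f\,Y(v_1,z_1)\cdots Y(v_n,z_n),\qquad f\in L_S^{\otimes n}[(z_i-z_j)^{-1}],\tag{7.1}$$
taken over nested formal contours around $S$, with $z_n$ innermost. They have three properties:

* they vanish on total derivatives;
* exchanging adjacent contours produces the residue of the operator product;
* they kill the vacuum if $f$ has no pole along $S$ in $z_n$.

### 7.2 A strict model

We adapt the chiral chain complex of Beilinson and Drinfeld, with its BV structure [BD, §§4.2–4.3], to chains supported at $S$. Define a non-unital commutative dg algebra
$$\mathcal Q_S=\{\omega\in L_S[t,dt]:\ \omega|_{t=0}\in O_S,\ \omega|_{t=1}=0\}.$$
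It is flat over $K$, and $\int_0^1$ is a quasi-isomorphism $\mathcal Q_S\to(L_S/O_S)[-1]$.

Choose a Tate resolution $\mathcal P\to\mathbb C$ in non-unital commutative dg algebras with a derivation $\partial$. It lies in degrees $\le0$ and is free over $\mathbb C[\partial]$. Let $1_{\mathcal P}$ be a lift of $1$.

Then $\mathcal N=V\otimes\mathcal P\otimes\mathcal Q_S$ is a non-unital dg vertex algebra, with translation operator $\partial_V+\partial_{\mathcal P}+\partial_z$. Its chiral chain complex is
$$\mathcal B_{K,S}=\bigoplus_{n\ge0}\mathcal B^n,\qquad\mathcal B^n=\Big(\mathcal N[1]^{\otimes n}[(z_i-z_j)^{-1}]\Big/\sum_i\operatorname{im}\partial_i\Big)_{\mathfrak S_n},$$
with tensor products over $K\otimes R$. The differential $D$ is the internal one plus a sum over pairs $i<j$. The term for a pair replaces $f\cdot v_i\otimes v_j$ by
$$\operatorname{Res}_{u=0}\ f|_{z_i=z_j+u}\,Y(v_i,u)v_j .$$
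The Borcherds identity gives $D^2=0$.

Since $\mathcal P^{\otimes n}$ is free over $\mathbb C[\partial_1,\dots,\partial_n]$, the quotient by the $\partial_i$ is exact in the remaining factors. So, apart from the grading of $V$, each $\mathcal B^n$ is a bounded-above complex of flat $K\otimes R$-modules. Up to quasi-isomorphism, we may replace $\mathcal Q_S$ in it by $(L_S/O_S)[-1]$. Filtering by $n$ then shows that $\mathcal B$ commutes with derived base change.

Concatenation makes $\mathcal B$ a graded commutative algebra. Each term of $D$ involves at most two points, so $D$ has order two. If the two points come from different factors of a product, then $f$ is regular at $z_i=z_j$. Only the singular part of $Y$ then contributes, and it is divisible by $e$. Since $e$ acts injectively, we can define a bracket of degree $-3$ by
$$D(bb')-(Db)b'-(-1)^{|b|}b\,Db'=e\{b,b'\}.\tag{7.2}$$

For disjoint $S,S'$, the ideals $\mathcal Q_S$ and $\mathcal Q_{S'}$ of $\mathcal Q_{S\sqcup S'}$ multiply to zero. So multiplication $\mathcal B_{K,S}\otimes\mathcal B_{K,S'}\to\mathcal B_{K,S\sqcup S'}$ respects both the product and $D$. Thus $\mathcal B$ is a strict $\mathfrak F$-algebra.

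For $f\in L_S$ of total residue $1$, put
$$u_f=|0\rangle\otimes1_{\mathcal P}\otimes f\,dt\in\mathcal B^1 .$$
This is a cocycle of degree zero. The vacuum has no singular operator products, so multiplication by $u_f$ commutes with $D$. Let $\mathcal F$ be the localization of $\mathcal B$ at all the $u_f$. It is again a strict $\mathfrak F$-algebra satisfying (7.2).

**Proposition 7.1.** *There is an $R$-linear quasi-isomorphism of $\mathfrak F$-algebras $\tau:\mathcal F_{K,S}\to V_{K,S}$.*

*Proof.* Define $\tau$ on $\mathcal B^n$ by time ordering. First apply $\mathcal P\to\mathbb C$. Then integrate over $(t_1,\dots,t_n)\in[0,1]^n$, with Koszul signs. On each simplex of the cube, apply (7.1) to the vacuum, placing the fields with smaller $t_i$ on the inner contours.

By Stokes' formula, $\tau$ is a chain map. The faces $t_i=1$ contribute zero by the definition of $\mathcal Q_S$. On a face $t_i=0$ the innermost insertion is regular, so it kills the vacuum. The two sides of a face $t_i=t_j$ differ by an exchange of contours, which is the $(i,j)$-term of $D$.

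The shuffle formula shows that $\tau$ respects the operations of $\mathfrak F$, and that $\tau(u_fb)=\tau(b)$. So $\tau$ extends to $\mathcal F$.

A map in the derived category of a noetherian ring is an isomorphism if it is one over every residue field [Ne, Lemma 2.12]. So we may assume that $K$ is a field.

For distinct points $x,y$, the function $z_1-z_2$ is invertible on $(L_x/O_x)\otimes(L_y/O_y)$. Filtering by $n$ gives $\mathcal B_S\simeq\bigotimes_{x\in S}\mathcal B_x$. Put $u_x=u_{1/(z-x)}$. On cohomology, $u_f$ acts as $\sum_x\operatorname{res}_x(f)\,u_x$, because the difference is the boundary of a chain whose $V$-component is the vacuum. It therefore suffices to show, for one point, that $u_x$ acts as a projection whose image $\tau$ identifies with $K\otimes V$.

For $n\ge2$, the function $z_1-z_2$ is locally nilpotent on $(L_x/O_x)^{\otimes n}$, so $\mathcal B^n$ is acyclic. Also $L_x/O_x$ is free of rank one over $K[\partial_z]$. Hence $H(\mathcal B^{\ge1})=K\otimes V$, and $\tau$ is an isomorphism on it.

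Multiplication by $u_x$ maps $\mathcal B=\mathcal B^0\oplus\mathcal B^{\ge1}$ into $\mathcal B^{\ge1}$, and $\tau u_x=\tau$. So on cohomology it is the projection onto $H(\mathcal B^{\ge1})$ along $\ker\tau$. ∎

### 7.3 The framed $E_4$-structure

Let $fD_4$ be the framed little 4-disks operad. By [SaW], an algebra over $H_\bullet(fD_4)$ is a commutative dg algebra with two anticommuting square-zero operators $\delta_e,\delta_p$ of degree $-3$, where $\delta_e$ has order two and $\delta_p$ is a derivation. We take these to be the basis of $H_3(SO(4))$ dual to $(e,p_1)$ under transgression.

Put $\mathcal G=\mathcal F\otimes\Lambda[\xi_e,\xi_p]$, with both $\xi$ of degree $3$. Define
$$\delta_e=-\partial/\partial\xi_e,\qquad \delta_p=-\partial/\partial\xi_p,\qquad d_{\mathcal G}=D-e\delta_e-p_1\delta_p,$$
$$b*b'=bb'-\xi_e\{b,b'\}.$$

These operations make $\mathcal G$ an $H_\bullet(fD_4)$-algebra. To check this we may invert $e$. By (7.2), the automorphism $1+\xi_eD/e$ carries $*$ to the original product. It conjugates $d_{\mathcal G}$ to the derivation $-e\delta_e-p_1\delta_p$. It fixes $\delta_p$, and it conjugates $\delta_e$ to the second-order operator $\delta_e+D/e$.

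The operations of $\mathfrak F$, extended by multiplication in $\Lambda[\xi_e,\xi_p]$, preserve this structure, because they respect the original product and $D$. So $\mathcal G$ is an $\mathfrak F$-algebra in $H_\bullet(fD_4)$-algebras.

We now use the formality theorem of Khoroshkin and Willwacher [KW, Corollaries 1.2 and 1.3]. It provides:

* a dg Hopf cooperad of graphs $\mathcal C$, which is of finite type in dimension four;
* a quasi-isomorphism of Hopf cooperads $\mathcal C\to H^\bullet(fD_4)$;
* compatible quasi-isomorphisms $\mathcal C(n)\to\Omega_{PL}(\mathcal D(n))$, where $\mathcal D$ is a simplicial model of $fD_4$.

Restriction from $\mathcal C^*$-algebras to $H_\bullet(fD_4)$-algebras is symmetric monoidal. It becomes an equivalence after inverting quasi-isomorphisms [Hi, §4.7].

Moreover, a $\mathcal C^*$-algebra is a $\mathcal D$-algebra in the category of complexes, simplicially enriched by polynomial forms. This functor is symmetric monoidal, because the maps $\mathcal C(n)\to\Omega_{PL}(\mathcal D(n))$ are algebra maps.

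Composing, we get a symmetric monoidal functor of ∞-categories from $H_\bullet(fD_4)$-algebras to framed $E_4$-algebras. It preserves underlying complexes. The operads in [KW] have no nullary operations, but our algebras and maps are quasi-unital, so they lift uniquely to unital ones [Lu, §5.4.4].

Let $\mathcal A$ be the image of $\mathcal G$ under this functor. By Proposition 7.1,
$$\mathcal A_{K,S}\simeq V_{K,S}\otimes^L_R\mathbb C .$$
This is the factorization algebra of $V/(e,p_1)$. So $\mathcal A$ satisfies base change and factorization, and is a twisted theory with the stated local operators.

Finally, $\delta_e$ and $\delta_p$ vanish on $\mathcal F\subset\mathcal G$. This gives a map of $\mathfrak F$-algebras $\mathcal F\to\mathcal A^{hSO(4)}$. The target is computed by adjoining the equivariant parameters $e',p_1'$ and adding $e'\delta_e+p_1'\delta_p$ to the differential. Using $\tau$, we may first replace $\mathcal F$ by the bounded-below module $V_{K,S}$.

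The result is the Koszul complex of $(e-e',\,p_1-p_1')$ on $V_{K,S}[e',p_1']$, whose cohomology is $V_{K,S}$. Hence the map is an equivalence, and it identifies $e$ and $p_1$ with the equivariant parameters. So the Ω-deformation of $\mathcal A$ is $V$. ∎

**Proof of the Main Theorem.** Necessity of ADE is Theorem B. For existence, apply Theorem C to the base change of $\mathcal W_{\mathfrak g}$ with the desired anomaly. The identification of the Ω-deformation is Theorem A. ∎
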